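\documentclass[12pt,a4paper]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsfonts,enumerate,mathtools,url}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}{Question}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bI}{\mathbf{I}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bS}{\mathbf{S}}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\dens}{dens}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\cl}{cl}

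\begin{document}
\title[On the Ax--Grothendieck theorem over arbitrary groups]{On the Ax--Grothendieck theorem for symbolic algebraic varieties over arbitrary groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be any group and let $X$ be a connected algebraic variety over an algebraically closed field $K$ of characteristic zero. Assume that $K$ is uncountable or that $X$ is complete. We prove that every injective algebraic cellular automaton $X(K)^G\to X(K)^G$ is surjective, and that its inverse is algebraic when $X$ is normal. For connected alphabets, this removes the soficity hypothesis from Gromov's surjunctivity theorem. It is also a non-linear extension of Kaplansky's theorem on the stable finiteness of $\C[G]$. The recent counterexample to Gottschalk's conjecture shows that neither connectedness nor the hypothesis on the characteristic can be dropped.
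\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

By the theorem of Ax and Grothendieck \cite{ax,ega}, an injective endomorphism of a complex algebraic variety $X$ is surjective. In~\cite{gromov}, Gromov carried this theorem over to equivariant endomorphisms of the infinite power $X^G$, where $G$ is a group. His argument approximates $G$ by finite objects, and the groups to which it applies have since been called sofic. This leaves the following problem.
\begin{quote}
For which varieties $X$ does the Ax--Grothendieck theorem hold for $X^G$ with no hypothesis on the group $G$?
\end{quote}
We show that it holds for all connected complex varieties. We begin with the definitions and with what was known.

Let $A$ be a set and let $G$ be a group, with identity element $1$. The elements of $A^G$ are called \emph{configurations}, and $G$ acts on them by $(gx)(h)\coloneqq x(g^{-1}h)$. A map $\tau\colon A^G\to A^G$ is a \emph{cellular automaton} if it has the form
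\begin{equation}\label{e:local}
\tau(x)(g)=f((g^{-1}x)\vert_M)\qquad (x\in A^G,\ g\in G)
\end{equation}
for a finite \emph{memory set} $M\subset G$ and a \emph{local defining map} $f\colon A^M\to A$ (see~\cite{book}). In this paper, a \emph{variety} over an algebraically closed field $K$ is a non-empty reduced separated $K$-scheme of finite type. It may be singular or reducible. When $A=X(K)$ for a variety $X$ and $f$ comes from a morphism $X^M\to X$, one calls $\tau$ an \emph{algebraic cellular automaton} over $(G,X,K)$.

The group $G$ is \emph{surjunctive} if every injective cellular automaton over $G$ with finite alphabet is surjective. Gottschalk~\cite{gottschalk} asked whether all groups have this property, and Gromov and Weiss \cite{gromov,weiss} established it for sofic groups. Following Gromov, algebraic alphabets were studied over residually finite groups in \cite{cc-alg,ccp-inj}. For amenable groups, Ceccherini-Silberstein, Coornaert, and Phung~\cite{ccp-goe} proved a Garden of Eden theorem for irreducible complete alphabets, and deduced that injectivity implies surjectivity in that setting \cite[Corollary~1.2]{ccp-goe}. The widest class of groups was reached by Phung \cite[Theorem~B]{phung-lef}. By reduction to finite fields, he showed that injective algebraic cellular automata are surjective whenever $G$ is surjunctive and $K$ is uncountable.

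This approach cannot reach all groups. Indeed, a recent preprint of OpenAI~\cite{openai} constructs a group that is not surjunctive, by disproving Kaplansky's direct finiteness conjecture in characteristic~$2$. In characteristic zero, on the other hand, Kaplansky~\cite{kaplansky} proved that all group algebras are stably finite. Equivalently, injective \emph{linear} cellular automata $(K^n)^G\to (K^n)^G$ are surjective for every group $G$ (see \cite[Chapter~8]{book}). Our main result says that linearity is not needed.

\begin{theorem}\label{t:main}
Let $G$ be a group and let $X$ be a connected variety over an algebraically closed field $K$ of characteristic zero. Suppose that $K$ is uncountable or that $X$ is complete. Then every injective algebraic cellular automaton $\tau$ over $(G,X,K)$ is surjective, and $\tau^{-1}$ is a cellular automaton. If moreover $X$ is normal, then $\tau^{-1}$ is algebraic.
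\end{theorem}

In characteristic zero, this removes amenability from \cite[Corollary~1.2]{ccp-goe} and weakens irreducibility to connectedness. For affine spaces, it reads as follows.

\begin{corollary}\label{c:poly}
Let $G$ be a group. Every injective cellular automaton $(\C^n)^G\to(\C^n)^G$ with polynomial local defining map is bijective, and its inverse is a cellular automaton with polynomial local defining map.
\end{corollary}

The hypothesis that $K$ is uncountable or $X$ is complete only serves to produce a left inverse. Theorem~\ref{t:main} will be deduced from the next statement, where $\sigma$ is not assumed to be algebraic.

\begin{theorem}\label{t:left}
Let $G$ be a group and let $X$ be a variety over an algebraically closed field $K$ of characteristic zero. Suppose that exactly one connected component of $X$ has dimension $\dim(X)$. Let $\tau$ be an algebraic cellular automaton over $(G,X,K)$ and let $\sigma\colon X(K)^G\to X(K)^G$ be a cellular automaton such that $\sigma\circ\tau=\Id$. Then $\tau\circ\sigma=\Id$. If $X$ is connected and normal, then $\sigma$ is algebraic.
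\end{theorem}

In particular, for such $X$, the monoid of algebraic cellular automata over $(G,X,K)$ is directly finite. This was known for surjunctive groups \cite[Theorem~C]{phung-kap}. The last assertion answers \cite[Question~1]{phung-lef} for connected normal alphabets. Theorem~\ref{t:left} also has a consequence in positive characteristic, with a bound that is independent of the group.

\begin{corollary}\label{c:large-p}
For all positive integers $n,m,r$, there is an integer $p_0$ with the following property. Let $G$ be a group and let $K$ be an algebraically closed field of characteristic $p>p_0$. Let $\sigma,\tau\colon (K^n)^G\to(K^n)^G$ be cellular automata with memory sets of cardinality at most $m$, the local defining map of $\tau$ being polynomial of degree at most $r$. If $\sigma\circ\tau=\Id$, then $\tau\circ\sigma=\Id$.
\end{corollary}

It follows from~\cite{openai} that Theorem~\ref{t:main} fails for the affine line in characteristic~$2$, and for the disjoint union of two copies of any complex variety. Nor can injectivity be weakened to pre-injectivity (see Section~\ref{sec:counter}).

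Here is the plan of the paper. Sections~\ref{sec:background} and~\ref{sec:ca} gather standard facts. In Section~\ref{sec:codim}, we show that a left-invertible algebraic cellular automaton cannot increase the codimension of a subvariety (Theorem~\ref{t:codim}). The model is the tiling argument for mean dimension in \cite[Section~5]{ccp-goe}, but tilings are replaced by invariant random packings, and F\o lner averages by von Neumann dimension. For a normal alphabet, it follows that the image is defined by Zariski open conditions and that the inverse is regular on it.

It remains to see that nothing is missing from the image. Section~\ref{sec:smooth} does this for smooth alphabets. As in Borel's proof of the Ax--Grothendieck theorem~\cite{borel}, a missing subvariety is detected in cohomology. Although the cohomology groups of $X^G$ are usually not finitely generated over $\C[G]$, the generators and the relations of the cohomology ring in each degree are, and we apply Kaplansky's theorem to both. Section~\ref{sec:mass} proves a surjectivity criterion for automata that do not increase an additive ``mass'' (Theorem~\ref{t:mass}). In Section~\ref{sec:main}, we take for the mass of a point first its embedding codimension, and then a kind of distance to a fixed irreducible component. This handles singular and reducible alphabets. We end with counterexamples and questions. The successive classes of connected alphabets are thus reached as follows:
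\[
\boxed{\text{smooth}}\xRightarrow{\ \text{Thm.~\ref{t:mass}}\ }
\boxed{\text{normal}}\xRightarrow{\ \text{Prop.~\ref{p:normal}}\ }
\boxed{\text{irreducible}}\xRightarrow{\ \text{Thms.~\ref{t:codim}, \ref{t:mass}}\ }
\boxed{\text{connected}}.
\]

\section{Background material and preliminary results}\label{sec:background}

Throughout this section, varieties are complex and are identified with their sets of closed points.

\subsection{Rational maps}

\begin{lemma}\label{l:factor}
Let $Z$ and $U$ be irreducible varieties, let $\beta\colon Z\to U$ be a dominant morphism, and let $\alpha\colon Z\to X$ be a morphism that is constant on the fibers of $\beta$. Then $\alpha=\nu\circ\beta$ for some rational map $\nu\colon U\dashrightarrow X$.
\end{lemma}

\begin{proof}
The image of $(\beta,\alpha)\colon Z\to U\times X$ contains a dense open subset of its closure. This subset projects injectively and dominantly to $U$. In characteristic zero, such a projection is birational.
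\end{proof}

\begin{lemma}\label{l:regular}
Let $\beta\colon Z\to U$ be a dominant morphism of irreducible varieties. Suppose that $U$ is normal and that all fibers of $\beta$ have dimension at most $\dim(Z)-\dim(U)$. Then the following hold:
\begin{enumerate}[\rm (i)]
\item $\beta$ is open;
\item if $\nu\colon U\dashrightarrow X$ is a rational map such that $\nu\circ\beta$ extends to a morphism $\alpha\colon Z\to X$, then $\nu$ is regular on $\beta(Z)$ and $\alpha=\nu\circ\beta$ everywhere.
\end{enumerate}
\end{lemma}

\begin{proof}
Every irreducible component of a fiber has dimension at least $\dim(Z)-\dim(U)$. Hence $\beta$ is equidimensional, and (i) is Chevalley's criterion \cite[14.4.4]{ega}.

Let $X'\subset X$ be an affine open subset with $Z'\coloneqq\alpha^{-1}(X')\neq\varnothing$, and let $\varphi$ be a regular function on $X'$. The rational function $\psi\coloneqq\varphi\circ\nu$ pulls back to a regular function on $Z'$. If $\psi$ were not regular on the normal variety $\beta(Z')$, it would have a pole along a divisor. Then $1/\psi$ would be regular and equal to zero at some point $\beta(z)$ with $z\in Z'$, contradicting the regularity of $\psi\circ\beta$ at $z$. So $\nu$ is regular on the open sets $\beta(Z')$, which cover $\beta(Z)$. The morphisms $\alpha$ and $\nu\circ\beta$ agree on a dense open set, hence everywhere.
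\end{proof}

\subsection{Cohomology}
We use singular cohomology with complex coefficients. For a smooth connected variety $U$, let $P(U)\subset H^*(U)$ be the image of $H^*(\overline U)$, where $\overline U$ is a smooth compactification of $U$. This is a graded subalgebra. By Deligne's theorem \cite[3.2.5 and 3.2.17]{deligne}, its part of degree $i$ is the term $W_iH^i(U)$ of the weight filtration. It is therefore independent of $\overline U$ and functorial. We record the following facts.
\begin{enumerate}[\rm (H1)]
\item For a morphism $h\colon U'\to U$, one has $h^*P(U)\subset P(U')$, with equality if $h$ is an open immersion. Also, $P(U\times U')=P(U)\otimes P(U')$, and $P(U)$ contains the class of every irreducible closed subvariety of $U$.
\item If $Z\subset U$ is closed of codimension at least $c$, then $H^i(U,U\setminus Z)=0$ for $i<2c$, and the classes of the irreducible components of $Z$ of codimension $c$ form a basis of $H^{2c}(U,U\setminus Z)$. These classes are compatible with isomorphisms, with enlarging $Z$, and with pull-back along projections $U\times U'\to U$.
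\end{enumerate}
Apart from functoriality, the assertions in (H1) follow by using a common compactification, a product of compactifications, and the closure of the subvariety. For (H2), see \cite[Section~19.1]{fulton-int}.

\subsection{Virtual Poincar\'e polynomials}
Every constructible subset $C$ of a variety has a \emph{virtual Poincar\'e polynomial} $[C]\in\Z[t]$ (see \cite[Section~4.5]{fulton-toric}). It is an isomorphism invariant, it is additive on finite disjoint unions and multiplicative on products, and it has positive leading coefficient if $C\ne\varnothing$. A bijection with constructible graph is a piecewise isomorphism, so it preserves $[\,\cdot\,]$.

A function $\Phi\colon C\to\Z$ is \emph{constructible} if it takes finitely many values and has constructible fibers. We then set
\[
\int_C\Phi\coloneqq\sum_{n\in\Z}n\,[\Phi^{-1}(n)]\in\Z[t].
\]
This integral is additive in $C$ and in $\Phi$, and it has two further properties of a finite sum:
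\begin{enumerate}[\rm (V1)]
\item if $\Phi\circ\iota=-\Phi$ for an involution $\iota$ of $C$ with constructible graph, then $\int_C\Phi=0$;
\item if $\Phi\le0$ and $\Phi$ is not identically zero, then $\int_C\Phi\ne0$.
\end{enumerate}

\subsection{Invariant random matrices}
Let $G$ be a countable group acting by measure-preserving transformations on a probability space $\Xi$. Let $\Lambda$ be a finite set, and let $G$ act on $G\times\Lambda$ by left multiplication on the first factor. An \emph{invariant random set} is a measurable map $\xi\mapsto I(\xi)\subset G\times\Lambda$ such that $I(g\xi)=gI(\xi)$. Its \emph{density} $\dens(I)$ is the expectation of $|I\cap(\{1\}\times\Lambda)|$.

Given two invariant random sets $I$ and $J$, an \emph{invariant random $I\times J$ matrix} is a family of measurable functions $a_{ij}\colon\Xi\to\C$, where $i,j\in G\times\Lambda$, such that $a_{gi,gj}(g\xi)=a_{ij}(\xi)$ and $a_{ij}(\xi)=0$ for $(i,j)\notin I(\xi)\times J(\xi)$. It has \emph{finite range} if there is a finite set $D\subset G$ such that $a_{(g,\lambda),(h,\mu)}=0$ whenever $g^{-1}h\notin D$.

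The next lemma is a form of the monotonicity of von Neumann dimension (cf.~\cite{lueck}). We include the usual proof.

\begin{lemma}\label{l:rank}
Let $a$ be an invariant random $I\times J$ matrix of finite range. Suppose that, almost surely, its columns span the space of finitely supported functions $I\to\C$. Then $\dens(I)\le\dens(J)$. If equality holds, the columns indexed by $J$ are almost surely linearly independent.
\end{lemma}

\begin{proof}
Divide each non-zero column by its Euclidean norm. The entries are now bounded by $1$, and each row and column has at most $|D||\Lambda|$ non-zero entries. So $a$ defines a bounded operator $\ell^2(J)\to\ell^2(I)$, which almost surely has dense image. Let $u$ be the partial isometry in its polar decomposition. As $u$ is the strong limit of $a(a^*a+1/n)^{-1/2}$, its entries form an invariant random matrix. Almost surely $uu^*=\Id$, while $u^*u$ is the orthogonal projection onto $(\ker a)^\perp$. Thus the rows of $u$ indexed by $I$ have norm $1$ and its columns have norm at most $1$. By invariance,
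\[
\dens(I)=\sum_{\lambda,\mu\in\Lambda}\sum_{g\in G}\mathbb E\,|u_{(1,\lambda),(g,\mu)}|^2
=\sum_{\lambda,\mu\in\Lambda}\sum_{g\in G}\mathbb E\,|u_{(g^{-1},\lambda),(1,\mu)}|^2\le\dens(J).
\]
In case of equality, all columns indexed by $J$ almost surely have norm $1$. Then every basis vector of $\ell^2(J)$ is orthogonal to $\ker a$, so $\ker a=0$.
\end{proof}

When $\Xi$ is a point, the case of equality gives Kaplansky's theorem.

\begin{corollary}[Kaplansky~\cite{kaplansky}]\label{c:kap}
Let $\phi$ be an endomorphism of a finitely generated free $\C[G]$-module. If $\phi$ is surjective, or if $\phi$ is injective with projective cokernel, then $\phi$ is bijective.
\end{corollary}

\begin{proof}
The first case follows from Lemma~\ref{l:rank}. In the second case $\phi$ has a left inverse, to which the first case applies.
\end{proof}

\section{Algebraic cellular automata}\label{sec:ca}

Let $G$ be a group, let $X$ be a variety over an algebraically closed field $K$, and put $A\coloneqq X(K)$. Let $\tau$ be an algebraic cellular automaton over $(G,X,K)$ with memory set $M$ and local defining morphism $f\colon X^M\to X$. We write $M^n$ for the $n$-fold product $M\cdots M\subset G$. For each finite set $\Omega\subset G$, Formula~\eqref{e:local} defines a morphism
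\[
\tau_\Omega\colon X^{\Omega M}\to X^\Omega,\qquad x\vert_{\Omega M}\mapsto\tau(x)\vert_\Omega .
\]
We denote its image by $Y_\Omega\subset A^\Omega$, and we denote by $\pr_g$ the projection on the coordinate~$g$.

\subsection{Uniform injectivity}

\begin{definition}
We say that $\tau$ is \emph{uniformly injective} if there is a finite set $N\subset G$ such that $\tau(x)\vert_N=\tau(x')\vert_N$ implies $x(1)=x'(1)$. A memory set $M$ is \emph{adapted} if $1\in M=M^{-1}$ and one can take $N=M$.
\end{definition}

Memory sets can be enlarged, so a uniformly injective $\tau$ has an adapted memory set $M$. There is then a unique map $\nu\colon Y_M\to A$ such that $\nu\circ\tau_M=\pr_1$. By equivariance, the maps
\[
\sigma_\Omega\colon Y_{\Omega M}\to A^\Omega,\qquad \sigma_\Omega(v)(g)\coloneqq\nu((g^{-1}v)\vert_M),
\]
send $\tau(x)\vert_{\Omega M}$ to $x\vert_\Omega$. Any extension of $\nu$ to $A^M$ defines a cellular automaton $\sigma$ with $\sigma\circ\tau=\Id$. Conversely, the existence of such a $\sigma$ implies uniform injectivity.

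Uniform injectivity passes to the powers of $\tau$. It also passes to the algebraic cellular automaton obtained by restricting $\tau$ to a locally closed subvariety $X'\subset X$ with $f((X')^M)\subset X'$.

The following compactness argument is standard (cf.~\cite{ccp-inj} and \cite[Section~4]{phung-lef}).

\begin{lemma}\label{l:uniform}
Suppose that $K$ is uncountable or that $X$ is complete. If $\tau$ is injective, then it is uniformly injective.
\end{lemma}

\begin{proof}
We may assume that $1\in M=M^{-1}$. For $n\ge1$, let $R_n\subset A^{M^{n+1}}\times A^{M^{n+1}}$ be the closed set of pairs $(u,u')$ with $\tau_{M^n}(u)=\tau_{M^n}(u')$, and let $R'_n\subset R_n$ be the open subset where $u(1)\ne u'(1)$. These sets form inverse sequences under restriction. Suppose that $\tau$ is not uniformly injective, so that no $R'_n$ is empty. We claim that $\varprojlim R'_n\ne\varnothing$.

Over an uncountable algebraically closed field, every inverse sequence of non-empty constructible sets, with transition maps induced by morphisms, has non-empty limit \cite[Lemma~B.2]{ccp-inj}. If instead $X$ is complete, the images of the $R_m$, $m\ge n$, in $R_n$ are closed, so they stabilize to a set $R_n^\infty$. The maps $R^\infty_{n+1}\to R^\infty_n$ are onto and $R_1^\infty$ meets $R_1'$. The claim follows in both cases.

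An element of the limit is a pair of distinct maps $H\to A$, where $H$ is the subgroup generated by $M$. Extending both by the same constant outside $H$, we get distinct configurations with the same image under $\tau$.
\end{proof}

\subsection{Reduction to the complex field}

\begin{lemma}\label{l:window}
Suppose that $M$ is adapted. Then $\tau$ is surjective if and only if $Y_{M^2}=A^{M^2}$.
\end{lemma}

\begin{proof}
The condition is clearly necessary. Assume that it holds, let $y\in A^G$, and put $x\coloneqq\sigma(y)$. Given $g\in G$, there is a configuration $x'$ such that $\tau(x')$ and $y$ agree on $gM^2$. Then $x'=\sigma(\tau(x'))$ and $x$ agree on $gM$. Hence $\tau(x)(g)=\tau(x')(g)=y(g)$.
\end{proof}

\begin{remark}\label{r:reduction}
Consider the following conditions: $\pr_1$ is constant on the fibers of $\tau_M$; the morphism $\tau_{M^2}$ is surjective; the closure of the image of $(\tau_M,\pr_1)$ in $X^M\times X$ projects isomorphically onto $X^M$. When $1\in M=M^{-1}$, they successively express that $M$ is adapted, that $\tau$ is then bijective, and that $\tau^{-1}$ is then algebraic. None of them is affected by an extension of algebraically closed fields, or by replacing $G$ with the subgroup generated by $M$. The same is true of the hypotheses on $X$ in Theorem~\ref{t:left}. Now $X$ and $f$ are defined over a countable algebraically closed subfield of $K$, and in characteristic zero this subfield embeds in $\C$. So it suffices to prove Theorem~\ref{t:left} for $K=\C$ and $G$ countable.
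\end{remark}

\noindent\textbf{Standing assumptions.} From here to the end of Subsection~\ref{ss:connected}, the group $G$ is countable, $X$ is a complex variety of dimension $d$, and $\tau$ is a uniformly injective algebraic cellular automaton over $(G,X,\C)$ with adapted memory set $M$.

\section{Injectivity and codimension}\label{sec:codim}

For a finite set $E\subset G$ and a non-empty closed set $V\subset X^E$, we put
\[
\codim(V)\coloneqq d|E|-\dim(V).
\]
We use this convention even when $X$ is not equidimensional.

\begin{theorem}\label{t:codim}
Let $\Omega\subset G$ be finite and non-empty, and let $V\subset X^{\Omega M}$ be an irreducible closed subset. Then the closure $W$ of $\tau_\Omega(V)$ in $X^\Omega$ satisfies $\codim(W)\le\codim(V)$.
\end{theorem}

\begin{proof}
Put $E\coloneqq\Omega M$ and fix an irreducible component $C$ of $X$ of dimension $d$. Call $T\subset G$ a \emph{packing} if the sets $tE$, $t\in T$, are pairwise disjoint. The sets $t\Omega\subset tE$ are then disjoint too.

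\emph{Step 1: the Jacobian matrix of a packing.}
For a packing $T$, let
\[
\Sigma_T\coloneqq\{x\in A^G: (t^{-1}x)\vert_E\in V\text{ for all }t\in T,\ \ x(g)\in C\text{ for all }g\notin TE\}.
\]
This is a product of copies of the irreducible varieties $V$ and $C$. Let $L_T$ be the union of the function fields of its finite subproducts. Consider the following two families of maps on $\Sigma_T$:
\begin{enumerate}[\rm (a)]
\item $x\mapsto(t^{-1}x)\vert_E\in V$ for $t\in T$, and $x\mapsto x(g)\in C$ for $g\notin TE$;
\item $x\mapsto(t^{-1}\tau(x))\vert_\Omega\in W$ for $t\in T$, and $x\mapsto\tau(x)(g)\in W_{T,g}$ for $g\notin T\Omega$.
\end{enumerate}
Here $W_{T,g}\subset X$ is the closure of $\{\tau(x)(g):x\in\Sigma_T\}$. Each of these maps is a dominant morphism defined on a finite subproduct, so its target is irreducible and the function field of the target embeds in $L_T$.

Choose once and for all a transcendence basis for the function field of $V$, of $W$, and of each irreducible closed subset of $X$. Pulling these bases back, we get a family $(z_i)_{i\in I_T}$ in $L_T$ from (a) and a family $(z'_j)_{j\in J_T}$ from (b). We index each function by the element $t$ or $g$ to which it is attached, together with a label recording which kind of map it comes from and its position in the basis. Thus $I_T,J_T\subset G\times\Lambda$ for a fixed finite set $\Lambda$.

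The $z_i$ form a transcendence basis of $L_T$ over $\C$. We claim that $L_T$ is algebraic over the field generated by the $z'_j$. Let $L'\subset L_T$ be the field generated by the function fields of the targets in (b). It is algebraic over the field generated by the $z'_j$. For every finite $F\subset G$, it contains the function field of the closure of the image of $x\mapsto\tau(x)\vert_F$. Since $\tau(x)\vert_{gM}$ determines $x(g)$, Lemma~\ref{l:factor} shows that $L'$ contains the function field of the closure of the image of $x\mapsto x(g)$, for every $g\in G$. These fields generate $L_T$, so $L'=L_T$ and the claim follows.

As the characteristic is zero, the $dz_i$ form a basis of the $L_T$-vector space of K\"ahler differentials of $L_T$ over $\C$, and the $dz'_j$ span this space. So there are finite sums
\[
dz'_j=\sum_{i\in I_T}a^T_{ij}\,dz_i,\qquad dz_i=\sum_{j\in J_T}b^T_{ji}\,dz'_j
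\]
with coefficients in $L_T$, and
\begin{equation}\label{e:span}
\sum_{j\in J_T}a^T_{i'j}\,b^T_{ji}=\delta_{i'i}\qquad\text{for all }i,i'\in I_T .
\end{equation}
The coefficients $a^T_{ij}$ are unique, and their construction commutes with translations. A function $z'_j$ attached to $h\in G$ only involves the factors of $\Sigma_T$ that meet $h(E\cup M)$. Hence there is a finite set $D$, independent of $T$, such that $a^T_{(g,\lambda),(h,\mu)}=0$ for $g^{-1}h\notin D$. For the same reason, up to translation by $h$, the rational functions in a column attached to $h$ depend only on $h^{-1}T\cap(E\cup M)E^{-1}$.

\emph{Step 2: a random packing.}
An irreducible complex variety carries a probability measure that vanishes on all proper Zariski closed subsets, for instance normalized Lebesgue measure on a coordinate ball in the smooth locus. By Fubini's theorem, this property is stable under finite products. Equip $V$ and $C$ with such measures and $[0,1]$ with Lebesgue measure. Let $G$ act by the shift on the product probability space
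\[
\Xi\coloneqq([0,1]\times V\times C)^G.
\]
For $\xi=(r_g,v_g,c_g)_{g\in G}$, set
\[
T\coloneqq\{t\in G: r_t>r_h\text{ for all }h\in tEE^{-1}\setminus\{t\}\}.
\]
This is a packing, because $EE^{-1}$ is symmetric. The event $1\in T$ has probability $\varepsilon\coloneqq1/|EE^{-1}|$. By disjointness, the events $1\in TE$ and $1\in T\Omega$ have probabilities $\varepsilon|E|$ and $\varepsilon|\Omega|$. So $I_T$ and $J_T$ are invariant random sets, and
\begin{align*}
\dens(I_T)&=\varepsilon\dim(V)+(1-\varepsilon|E|)d=d-\varepsilon\codim(V),\\
\dens(J_T)&\le\varepsilon\dim(W)+(1-\varepsilon|\Omega|)d=d-\varepsilon\codim(W).
\end{align*}

Define $x\in\Sigma_T$ by $(t^{-1}x)\vert_E=v_t$ for $t\in T$ and $x(g)=c_g$ for $g\notin TE$. Let $a_{ij}(\xi)$ be the value of $a^T_{ij}$ at $x$, or $0$ if this value is undefined. By Step~1, this is an invariant random $I_T\times J_T$ matrix of finite range. Once the $r_g$ are fixed, the countably many rational functions in~\eqref{e:span} are almost surely all defined at $x$. Hence the columns almost surely span the finitely supported functions on $I_T$. Lemma~\ref{l:rank} gives $\dens(I_T)\le\dens(J_T)$, and the theorem follows.
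\end{proof}

\begin{proposition}\label{p:normal}
Suppose that $X$ is irreducible, and let $\pi\colon\widetilde X\to X$ be its normalization. Then the following hold:
\begin{enumerate}[\rm (i)]
\item there is a uniformly injective algebraic cellular automaton $\widetilde\tau$ over $(G,\widetilde X,\C)$ such that $\pi^G\circ\widetilde\tau=\tau\circ\pi^G$;
\item if $X$ is normal, then every $Y_\Omega$ is a dense open subset of $X^\Omega$, and $\nu$ and all the maps $\sigma_\Omega$ are morphisms.
\end{enumerate}
\end{proposition}

\begin{proof}
Theorem~\ref{t:codim}, applied to $V=X^{\Omega M}$, shows that $\tau_\Omega$ is dominant. Applied to an irreducible component $V$ of a fiber of $\tau_\Omega$, it gives
\begin{equation}\label{e:fiber}
\dim(V)\le d|\Omega M|-d|\Omega| .
\end{equation}
The variety $\widetilde X^M$ is normal and $f\circ\pi^M\colon\widetilde X^M\to X$ is dominant. So this morphism lifts to $\widetilde f\colon\widetilde X^M\to\widetilde X$, which defines $\widetilde\tau$. Since $\pi$ is finite and birational, each $\widetilde\tau_\Omega$ is dominant and its fibers satisfy the bound~\eqref{e:fiber}. By Lemma~\ref{l:regular}.(i), $\widetilde\tau_\Omega$ is open.

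By Lemma~\ref{l:factor}, the projection $\pr_1\colon X^{M^2}\to X$ factors rationally through $\tau_M$. As $\pi$ is birational, there is a rational map $\widetilde\nu\colon\widetilde X^M\dashrightarrow\widetilde X$ with $\widetilde\nu\circ\widetilde\tau_M=\pr_1$. By Lemma~\ref{l:regular}.(ii), $\widetilde\nu$ is regular on the image of $\widetilde\tau_M$ and this identity holds at every point. Thus $\widetilde\tau$ is uniformly injective, which proves (i). When $X$ is normal we have $\widetilde\tau=\tau$ and $\widetilde\nu=\nu$, which proves (ii).
\end{proof}

\section{Cohomology and surjectivity}\label{sec:smooth}

\subsection{Infinite tensor powers}
Let $R=\bigoplus_{i\ge0}R^i$ be a finite-dimensional graded-commutative $\C$-algebra with $R^0=\C$. We use a superscript $+$ for the part of positive degree. Let
\[
\bR\coloneqq\bigotimes_{g\in G}R
\]
be the direct limit of the graded tensor products indexed by the finite subsets of $G$. The group $G$ acts on this algebra by permuting the factors, with the usual signs.

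\begin{lemma}\label{l:hopf}
With this notation, the following hold:
\begin{enumerate}[\rm (i)]
\item for $i>0$, the $\C[G]$-module $\bR^i$ is projective;
\item in each degree, $\bR^+/(\bR^+)^2$ is a finitely generated free $\C[G]$-module;
\item every surjective $G$-equivariant endomorphism $\phi$ of the graded algebra $\bR$ is injective.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\bR^+=\bigoplus_F\bigotimes_{g\in F}R^+$, where $F$ runs over the non-empty finite subsets of $G$. The group permutes these summands with finite stabilizers. So $\bR^i$ is a direct sum of modules induced from finite subgroups, and (i) follows from Maschke's theorem.

Choose a graded complement $V$ of $(R^+)^2$ in $R^+$ and let $S$ be the free graded-commutative algebra on $V$. Then $R=S/I$ for a graded ideal $I\subset(S^+)^2$. The algebra $\bS\coloneqq\bigotimes_{g\in G}S$ is free graded-commutative on $\C[G]\otimes V$, and $\bR=\bS/\bI$, where $\bI$ is generated by the copies $I_g$ of $I$. Therefore
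\begin{equation}\label{e:generators}
\bR^+/(\bR^+)^2=\bS^+/(\bS^+)^2=\C[G]\otimes V,
\end{equation}
which gives (ii). We also have
\begin{equation}\label{e:relations}
\bI/\bS^+\bI\cong\C[G]\otimes(I/S^+I).
\end{equation}
Indeed, the natural map from right to left is onto. To see that it is injective, use for each $g$ the retraction of $\bS$ onto its $g$-th factor that kills the positive degrees of the other factors. It maps $\bS^+\bI$ into $S^+I$, is the identity on $I_g$, and vanishes on $I_h$ for $h\ne g$.

Now let $\phi$ be as in (iii). Since $\bS$ is free on a free $\C[G]$-module, $\phi$ lifts to an equivariant endomorphism $\psi$ of the graded algebra $\bS$, and $\psi(\bI)\subset\bI$. The map induced on~\eqref{e:generators} is surjective, hence bijective by Corollary~\ref{c:kap}. So $\psi$ is bijective on each quotient $(\bS^+)^n/(\bS^+)^{n+1}$, which is the $n$-th graded symmetric power of~\eqref{e:generators}. This filtration is finite in each degree, so $\psi$ is an automorphism. Consequently
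\begin{equation}\label{e:kernel}
\ker\phi=\psi^{-1}(\bI)/\bI\cong\bI/\psi(\bI).
\end{equation}

We show by induction on the degree $k$ that $\psi(\bI^k)=\bI^k$. This is clear for $k=0$. If it holds in degrees less than $k$, then $\psi$ maps the degree $k$ part $N\coloneqq\sum_{j<k}\bS^{k-j}\bI^j$ of $\bS^+\bI$ onto itself. So $\psi$ induces an injective endomorphism of $\bI^k/N$, and this module is finitely generated and free by~\eqref{e:relations}. By~\eqref{e:kernel}, the cokernel is isomorphic to the kernel of the surjection $\phi\colon\bR^k\to\bR^k$. This kernel is projective by (i), so it vanishes by Corollary~\ref{c:kap}. This completes the induction and proves (iii).
\end{proof}

\subsection{Smooth alphabets}

\begin{theorem}\label{t:smooth}
If $X$ is smooth and connected, then $\tau$ is surjective.
\end{theorem}

\begin{proof}
By Proposition~\ref{p:normal}.(ii), each $Z_\Omega\coloneqq X^\Omega\setminus Y_\Omega$ is a proper closed subset of $X^\Omega$. Suppose that $\tau$ is not surjective. By Lemma~\ref{l:window}, some $Z_\Omega$ is non-empty. Let $c\ge1$ be the least codimension of a non-empty $Z_\Omega$, as $\Omega$ runs over the finite subsets of $G$.

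For $\Omega\subset\Omega'$, the projection $X^{\Omega'}\to X^\Omega$ sends $Y_{\Omega'}$ onto $Y_\Omega$. We can thus form the graded algebras
\[
\bH\coloneqq\varinjlim H^*(X^\Omega)=\bigotimes_{g\in G}H^*(X),\qquad
\bH_Y\coloneqq\varinjlim H^*(Y_\Omega),
\]
on which $G$ acts, and the restriction map $\rho\colon\bH\to\bH_Y$. The morphisms $\tau_\Omega\colon X^{\Omega M}\to Y_\Omega$ and $\sigma_\Omega\colon Y_{\Omega M}\to X^\Omega$ induce equivariant homomorphisms $\tau^*\colon\bH_Y\to\bH$ and $\sigma^*\colon\bH\to\bH_Y$. They are inverse to each other, because $\sigma_\Omega\circ\tau_{\Omega M}$ and $\tau_\Omega\circ\sigma_{\Omega M}$ are projections. Put $\phi\coloneqq\tau^*\circ\rho\colon\bH\to\bH$.

Let $\CC$ be the set of all cylinders $\{x\in A^G:x\vert_\Omega\in C\}$, where $\Omega$ is finite and $C$ is an irreducible component of $Z_\Omega$ of codimension $c$. It is a non-empty $G$-set. Since $\varnothing\ne C\ne A^\Omega$, an element $g$ with $g\Omega\cap\Omega=\varnothing$ cannot fix this cylinder. So the stabilizers are finite, and the permutation module $\C[\CC]$ is non-zero and projective.

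If $\Omega\subset\Omega'$ and $C$ is as above, then $C\times X^{\Omega'\setminus\Omega}$ lies in $Z_{\Omega'}$. By minimality of $c$, it is an irreducible component of $Z_{\Omega'}$. Hence (H2) shows that $\varinjlim H^i(X^\Omega,Y_\Omega)$ is zero for $i<2c$ and equals $\C[\CC]$ for $i=2c$. Take the limit of the long exact sequences of the pairs $(X^\Omega,Y_\Omega)$, and identify $\bH_Y$ with $\bH$ by $\tau^*$. We find that $\phi$ is bijective in degrees at most $2c-2$, and we get an exact sequence of $\C[G]$-modules
\begin{equation}\label{e:gysin}
0\longrightarrow\bH^{2c-1}\xrightarrow{\ \phi\ }\bH^{2c-1}\longrightarrow\C[\CC]\xrightarrow{\ \cl\ }\bH^{2c}\xrightarrow{\ \phi\ }\bH^{2c},
\end{equation}
where $\cl$ is the cycle class map.

We claim that $\cl=0$. By (H1), its image lies in the $\phi$-invariant subalgebra
\[
\bP\coloneqq\varinjlim P(X^\Omega)=\bigotimes_{g\in G}P(X).
\]
Let $\alpha\in P(X^\Omega)$. Again by (H1), the class $\sigma_\Omega^*\alpha$ lies in $P(Y_{\Omega M})$, so it is the restriction of some $\beta\in P(X^{\Omega M})$. Then $\phi(\beta)=\tau^*\sigma^*\alpha=\alpha$. Thus $\phi$ maps $\bP$ onto itself, and it is injective on $\bP$ by Lemma~\ref{l:hopf}.(iii). As $\phi\circ\cl=0$, the claim follows.

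By~\eqref{e:gysin}, $\phi$ is therefore injective on $\bH^{2c-1}$ with cokernel $\C[\CC]$. Let $N$ be the part of degree $2c-1$ of $(\bH^+)^2$. Since $\phi$ is bijective in lower degrees, $\phi(N)=N$. So $\phi$ induces an injective endomorphism of $\bH^{2c-1}/N$, still with cokernel $\C[\CC]$. The module $\bH^{2c-1}/N$ is finitely generated and free by Lemma~\ref{l:hopf}.(ii), while $\C[\CC]$ is non-zero and projective. This contradicts Corollary~\ref{c:kap}.
\end{proof}

\section{Conservation of mass and surjectivity}\label{sec:mass}

Given a function $w\colon A\to\N$, a subset $E\subset G$, and $u\in A^E$, we call
\[
w(u)\coloneqq\sum_{g\in E}w(u(g))\in\N\cup\{\infty\}
\]
the \emph{mass} of $u$. If $1\in E$ and $b\in A$, we write $u^b$ for the element of $A^E$ obtained from $u$ by replacing its value at $1$ with $b$. In this section, the variety $X$ is arbitrary.

\begin{theorem}\label{t:mass}
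Let $w\colon A\to\N$ be a constructible function such that $B\coloneqq w^{-1}(0)$ is non-empty. Suppose that
\begin{enumerate}[\rm (M1)]
\item $\tau(B^G)=B^G$;
\item $w(\tau(x))\le w(x)$ for every configuration $x$ of finite mass.
\end{enumerate}
Then $\tau$ is surjective.
\end{theorem}

The proof compares the average mass at one site before and after applying $\tau$. Conservation of mass forces the two averages to agree, whereas a missing configuration of least mass would make the second one smaller. The argument is suggested by the link between conserved quantities and invariant Gibbs measures, for which see~\cite{kari-taati} in the case of finite alphabets over $\Z^n$.

\begin{proof}
Let $\Gamma_k$ be the set of configurations of mass $k$. We show by induction that $\tau(\Gamma_k)=\Gamma_k$. Every element of $A^{M^2}$ extends to a configuration of finite mass, so the theorem will follow from Lemma~\ref{l:window}.

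The case $k=0$ is (M1). Let $k\ge1$ and assume that $\tau(\Gamma_j)=\Gamma_j$ for $j<k$. By (M2) and injectivity, $\tau(\Gamma_k)\subset\Gamma_k$. Thus
\begin{equation}\label{e:conserved}
w(\tau(x))=w(x)\qquad\text{whenever }w(x)\le k .
\end{equation}
Define $\varphi\colon A^M\to\Z$ by $\varphi(u)\coloneqq w(f(u))-w(u(1))$, and put
\[
p_j\coloneqq\int_{\{u\in A^M:\ w(u)=j\}}\varphi .
\]
For a finite set $E\supset M$, let
\[
\Pi(E,j)\coloneqq\{(u,b)\in A^E\times A: w(u)+w(b)=j\}.
\]
This constructible set is preserved by the involution $\iota(u,b)\coloneqq(u^b,u(1))$.

\emph{Step 1: $p_j=0$ for $0\le j\le k$.}
By (M1), $\varphi$ vanishes on $B^M$, so $p_0=0$. Let $1\le j\le k$ and assume that $p_i=0$ for $i<j$. Put $\Pi\coloneqq\Pi(M^2,j)$ and
\[
\Psi(u)\coloneqq\sum_{g\in M}\varphi((g^{-1}u)\vert_M)\qquad(u\in A^{M^2}).
\]
Given $(u,b)\in\Pi$, extend $u$ to a configuration $x$ using letters of $B$. Both $x$ and $x^b$ have mass at most $k$. By~\eqref{e:conserved}, the sum $\sum_{g\in G}\varphi((g^{-1}x)\vert_M)$, which has finitely many non-zero terms, vanishes. So does the corresponding sum for $x^b$. The terms with $g\notin M$ are the same in both sums, because then $1\notin gM$. Hence $\Psi(u)=\Psi(u^b)$. Applying (V1) to $\iota$, we get
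\[
0=\int_\Pi\bigl(w(u(1))-w(b)\bigr)\Psi(u)
=\sum_{g\in M}\int_\Pi\bigl(w(u(1))-w(b)\bigr)\,\varphi((g^{-1}u)\vert_M).
\]
In the term indexed by $g$, make the change of variables $u\mapsto u\circ\theta$, where $\theta$ is a permutation of $M^2$ that extends the map $M\to gM$, $h\mapsto gh$. This preserves $\Pi$ and turns the integrand into $(w(u(g^{-1}))-w(b))\varphi(u\vert_M)$. Summing over $g\in M=M^{-1}$ gives
\[
0=\int_\Pi\bigl(w(u\vert_M)-|M|\,w(b)\bigr)\,\varphi(u\vert_M).
\]
Partition $\Pi$ according to the values of $i\coloneqq w(u\vert_M)$ and of $w(b)$. Each piece is the product of $\{v\in A^M:w(v)=i\}$ with a constructible subset of $A^{M^2\setminus M}\times A$, so it contributes a multiple of $p_i$. Only the piece with $i=j$ remains, and on it all the other coordinates lie in $B$. We obtain
\[
j\,p_j\,[B]^{|M^2\setminus M|+1}=0
\]
in $\Z[t]$. Since $[B]\ne0$, it follows that $p_j=0$.

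\emph{Step 2: $\tau(\Gamma_k)=\Gamma_k$.}
Suppose that $z\in\Gamma_k\setminus\tau(\Gamma_k)$. After a translation, we may assume that $w(z(1))>0$. Pick $o\in B$. By the induction hypothesis, $z^o=\tau(x_*)$ for a configuration $x_*$ of mass $k-w(z(1))$. Choose a finite set $E\supset M$ outside which $x_*$ takes its values in $B$, and identify $A^E$ with the set of configurations that agree with $x_*$ outside $E$. This identification preserves mass. On $\Pi\coloneqq\Pi(E,k)$, consider the function
\[
\Phi(x,b)\coloneqq w(\tau(x)(1))-w(b)=\varphi(x\vert_M)+\bigl(w(x(1))-w(b)\bigr).
\]
The integral of the first summand on the right is a $\Z[t]$-linear combination of $p_0,\dots,p_k$. The second summand changes sign under $\iota$. Hence, by Step~1 and (V1),
\begin{equation}\label{e:zero}
\int_\Pi\Phi=0 .
\end{equation}

Say that two elements $(x,b)$ and $(x',b')$ of $\Pi$ are \emph{partners} if
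\[
\tau(x')=\tau(x)^b\quad\text{and}\quad b'=\tau(x)(1).
\]
This relation is symmetric. It is constructible, since the configurations $\tau(x)$, $x\in A^E$, all agree outside $EM$. As $\tau$ is injective, each element has at most one partner. So the relation is the graph of an involution of the constructible set $\Pi'\subset\Pi$ of elements that have a partner. This involution changes the sign of $\Phi$. By (V1) and~\eqref{e:zero},
\begin{equation}\label{e:zero2}
\int_{\Pi\setminus\Pi'}\Phi=0 .
\end{equation}

Let $(x,b)\in\Pi$, put $b'\coloneqq\tau(x)(1)$, and suppose that $w(b')>0$. By~\eqref{e:conserved}, the configuration $\tau(x)^b$ has mass $k-w(b')<k$. So it equals $\tau(x')$ for some $x'$ of mass $k-w(b')$. Since $\tau(x)$ and $\tau(x')$ agree outside $\{1\}$ and $M$ is adapted, $x$ and $x'$ agree outside $M\subset E$. Therefore $(x',b')$ belongs to $\Pi$ and is a partner of $(x,b)$. It follows that on $\Pi\setminus\Pi'$ we have $w(\tau(x)(1))=0$, and so $\Phi(x,b)=-w(b)\le0$.

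Finally, the element $(x_*,z(1))$ of $\Pi$ has no partner. Indeed, a partner would be a pair $(x',o)$ with $x'\in\Gamma_k$ and $\tau(x')=z$. As $\Phi(x_*,z(1))=-w(z(1))<0$, Property (V2) contradicts~\eqref{e:zero2}.
\end{proof}

\begin{remark}
Theorem~\ref{t:mass} applies to finite alphabets. Take $A=\{0,\dots,q\}$ and $w(a)=a$. We find that, over any group, an injective cellular automaton that preserves the sum of the values of every finitely supported configuration is surjective.
\end{remark}

\section{Main results}\label{sec:main}

\subsection{Irreducible alphabets}

\begin{lemma}\label{l:index}
Suppose that $X$ is irreducible and normal. For $a\in A$, put $w(a)\coloneqq\dim(T_aX)-d$, where $T_aX$ is the Zariski tangent space. If $x,x'\in A^G$ agree outside a finite set, then
\[
\sum_{g\in G}\bigl(w(\tau(x)(g))-w(\tau(x')(g))\bigr)=\sum_{g\in G}\bigl(w(x(g))-w(x'(g))\bigr).
\]
\end{lemma}

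\begin{proof}
Put $y\coloneqq\tau(x)$. The differentials of $f$ at the points $(g^{-1}x)\vert_M$ define a linear map
\[
D_x\colon\bigoplus_{g\in G}T_{x(g)}X\to\bigoplus_{g\in G}T_{y(g)}X .
\]
By Proposition~\ref{p:normal}.(ii), $\nu$ is a morphism on an open subset of $X^M$, so its differentials define a linear map in the opposite direction. We have $\nu\circ\tau_M=\pr_1$ on $X^{M^2}$ and $f\circ\sigma_M=\pr_1$ on the open set $Y_{M^2}$. By the chain rule, the two linear maps are mutually inverse.

Let $F$ be a finite set outside which $x$ and $x'$ agree, and let $\Omega\coloneqq FM$. Let $\Delta_x$ be the composite of $D_x$ with the projection onto $\bigoplus_{g\notin\Omega}T_{y(g)}X$. As $D_x$ is bijective, $\ker\Delta_x$ has dimension $\sum_{g\in\Omega}\dim(T_{y(g)}X)$. For $g\notin\Omega$, we have $gM\cap F=\varnothing$. So $\Delta_x$ vanishes on $\bigoplus_{g\in F}T_{x(g)}X$, and its restriction $\Delta$ to $\bigoplus_{g\notin F}T_{x(g)}X$ depends only on $x\vert_{G\setminus F}$. Therefore
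\[
\sum_{g\in\Omega}\dim(T_{y(g)}X)-\sum_{g\in F}\dim(T_{x(g)}X)=\dim(\ker\Delta).
\]
The same formula holds for $x'$, with the same right-hand side. Subtracting gives the lemma.
\end{proof}

\begin{proposition}\label{p:irreducible}
If $X$ is irreducible, then $\tau$ is surjective.
\end{proposition}

\begin{proof}
The normalization map is surjective. So, by Proposition~\ref{p:normal}.(i), we may assume that $X$ is normal. Let $w$ be as in Lemma~\ref{l:index}. This function is non-negative and constructible, and $B\coloneqq w^{-1}(0)$ is the smooth locus of $X$.

There is a configuration $x_0\in B^G$ with $\tau(x_0)\in B^G$. Indeed, $f$ is dominant, so $f^{-1}(B)$ is a dense open subset of $X^M$. If the values of $x_0$ are drawn independently from a measure that vanishes on proper Zariski closed subsets of $X$, then $x_0$ almost surely has the required property.

Given $u\in B^M$, let $x$ be equal to $u$ on $M$ and to $x_0$ elsewhere. Lemma~\ref{l:index} gives $w(\tau(x))=0$, so $f(u)\in B$. Thus $\tau$ restricts to the smooth connected variety $B$, and (M1) holds by Theorem~\ref{t:smooth}. Every configuration $x$ of finite mass agrees with an element of $B^G$ outside a finite set, so Lemma~\ref{l:index} gives $w(\tau(x))=w(x)$. We conclude by Theorem~\ref{t:mass}.
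\end{proof}

\subsection{Reducible alphabets}\label{ss:connected}

\begin{proposition}\label{p:connected}
If $X$ is connected, then $\tau$ is surjective.
\end{proposition}

\begin{proof}
Let $C$ be an irreducible component of $X$ of dimension $d$. By Theorem~\ref{t:codim} with $\Omega=\{1\}$, the closure $C'$ of $f(C^M)$ is again such a component, and $\tau(C^G)\subset(C')^G$. The map $C\mapsto C'$ acts on a finite set, so it has a periodic point. It is enough to prove that some power of $\tau$ is surjective. Replacing $\tau$ by a power, and $M$ by a memory set adapted to it, we may thus fix a component $C$ of dimension $d$ with $f(C^M)\subset C$. By Proposition~\ref{p:irreducible},
\begin{equation}\label{e:vacuum}
\tau(C^G)=C^G .
\end{equation}

A \emph{chain} to a point $a\in A$ is a sequence of non-empty irreducible closed subsets of $X$ of the form
\[
C=V_0\supset V_1\subset V_2\supset V_3\subset\dots\subset V_{2n}\ni a ,
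\]
where $n\ge0$ and the inclusions need not be strict. Its \emph{cost} is $\sum_i(d-\dim(V_i))$. Chains exist because $X$ is connected: take irreducible components for the even terms and points for the odd ones. Let $w(a)$ be the least cost of a chain to $a$. Enlarging $V_{2n}$ to an irreducible component does not increase the cost. So $w(a)$ depends only on the set of components containing $a$, and $w$ is constructible. A chain of cost zero is constant, so $w^{-1}(0)=C$. Hence (M1) is~\eqref{e:vacuum}.

To check (M2), let $x$ be a configuration of finite mass. For each $g\in G$, choose a chain $(V_{i,g})_i$ to $x(g)$ of cost $w(x(g))$, with $n=0$ if $x(g)\in C$. Inserting copies of $C$ at the beginning, we can give all these chains the same length $2n$ without changing their costs. Let $\Omega\subset G$ be finite and non-empty, and put
\[
U_i\coloneqq\prod_{g\in\Omega M}V_{i,g},\qquad W_i\coloneqq\overline{\tau_\Omega(U_i)},\qquad W_{i,g}\coloneqq\overline{\pr_g(W_i)}\quad(g\in\Omega).
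\]
These sets are irreducible, and the constructions preserve inclusions. Moreover $W_{0,g}=C$ by~\eqref{e:vacuum}, and $\tau(x)(g)\in W_{2n,g}$. So $(W_{i,g})_i$ is a chain to $\tau(x)(g)$. It follows that
\begin{align*}
w(\tau(x)\vert_\Omega)&\le\sum_i\sum_{g\in\Omega}(d-\dim(W_{i,g}))\\
&\le\sum_i\codim(W_i)&&\text{(since $W_i\subset\textstyle\prod_{g\in\Omega}W_{i,g}$)}\\
&\le\sum_i\codim(U_i)&&\text{(by Theorem~\ref{t:codim})}\\
&=w(x\vert_{\Omega M})\le w(x).
\end{align*}
As $\Omega$ is arbitrary, (M2) holds, and Theorem~\ref{t:mass} applies.
\end{proof}

\begin{proposition}\label{p:top}
If exactly one connected component of $X$ has dimension $d$, then $\tau$ is surjective.
\end{proposition}

\begin{proof}
Let $X_a$ be the connected component of $a\in A$ and put $w(a)\coloneqq d-\dim(X_a)$. Then $B\coloneqq w^{-1}(0)$ is connected. Let $x\in A^G$ and let $\Omega\subset G$ be finite and non-empty. The connected set $\prod_{g\in\Omega M}X_{x(g)}$ contains an irreducible closed set of codimension $w(x\vert_{\Omega M})$. It is mapped by $\tau_\Omega$ into the connected component $\prod_{g\in\Omega}X_{\tau(x)(g)}$, which has codimension $w(\tau(x)\vert_\Omega)$. So Theorem~\ref{t:codim} gives $w(\tau(x)\vert_\Omega)\le w(x)$, and (M2) holds. In particular $\tau(B^G)\subset B^G$, and (M1) follows from Proposition~\ref{p:connected}. We apply Theorem~\ref{t:mass} once more.
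\end{proof}

\subsection{Proofs of the statements in the introduction}

\begin{proof}[Proof of Theorem~\ref{t:left}]
The relation $\sigma\circ\tau=\Id$ shows that $\tau$ is uniformly injective. By Remark~\ref{r:reduction}, we may assume that $K=\C$ and that $G$ is countable. Then $\tau$ is surjective by Proposition~\ref{p:top}, so $\sigma=\tau^{-1}$. If $X$ is connected and normal, it is irreducible. By Proposition~\ref{p:normal}.(ii), the local defining map $\nu$ of $\tau^{-1}$ is then a morphism on $Y_M=X^M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main} and Corollary~\ref{c:poly}]
By Lemma~\ref{l:uniform}, $\tau$ has a left inverse that is a cellular automaton, so Theorem~\ref{t:left} applies. The corollary is the case $X=\mathbb A^n_\C$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:large-p}]
The automaton $\tau$ has an adapted memory set $M$ with $|M|\le4m+1$. The polynomial maps $\tau_M$ and $\tau_{M^2}$ are determined by $f$ and by a finite table, consisting of the sets $\{1\}\subset M\subset M^2\subset M^3$ and the multiplication map $M^2\times M\to M^3$. Up to isomorphism, only finitely many such tables occur in groups. For each of them, consider the assertion: for every polynomial map $f\colon(K^n)^M\to K^n$ of degree at most $r$, if $\pr_1$ is constant on the fibers of $\tau_M$, then $\tau_{M^2}$ is surjective. This is a first-order sentence about the field $K$. It holds in $\C$, by Theorem~\ref{t:left} applied to a group in which the table occurs. By the Lefschetz principle, there is $p_0$ such that these finitely many sentences hold in all algebraically closed fields of characteristic $p>p_0$. Lemma~\ref{l:window} finishes the proof.
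\end{proof}

\section{Counterexamples}\label{sec:counter}

The first two examples rest on the main result of the preprint~\cite{openai}, which is not used in any of the preceding proofs: there are a finite field $F$ of characteristic $2$, a group $G_0$, and elements $a,b\in F[G_0]$ such that $ab=1$ and $ba\ne1$.

We first see that the hypothesis on the characteristic is needed in Theorems~\ref{t:main} and~\ref{t:left}.

\begin{example}\label{ex:char}
Let $K$ be an uncountable algebraically closed field containing $F$. View the elements of $K^{G_0}$ as formal sums $\sum_gx(g)g$, and put $\tau(x)\coloneqq xa$ and $\sigma(x)\coloneqq xb$. These are linear cellular automata, and so they are algebraic over $(G_0,\mathbb A^1_K,K)$. We have $\sigma\circ\tau=\Id$ and $\tau\circ\sigma\ne\Id$. Hence $\tau$ is uniformly injective and not surjective.
\end{example}

Next, two connected components of maximal dimension are enough for both theorems to fail over $\C$.

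\begin{example}
The group $F^\times$ is cyclic of odd order, so the ring $\mathbb F_2[F^\times]$ is a product of fields. It maps onto $F$, which is therefore one of the factors. Thus $F[G_0]$ is a direct factor of $\mathbb F_2[G_1]$, where $G_1\coloneqq G_0\times F^\times$, and $\mathbb F_2[G_1]$ has a one-sided unit that is not a unit. As in Example~\ref{ex:char}, we get a left-invertible, non-surjective cellular automaton $\tau_1$ on $\{0,1\}^{G_1}$.

Let $X'$ be any complex variety and let $X\coloneqq\{0,1\}\times X'$ be the disjoint union of two copies of $X'$. Then $\tau_1\times\Id$ is an algebraic cellular automaton over $(G_1,X,\C)$ that is uniformly injective and not surjective.
\end{example}

Finally, recall that $\tau$ is \emph{pre-injective} if distinct configurations that agree outside a finite set have distinct images.

\begin{example}
Let $G$ be the free group of rank $2$ and let $X$ be the square of a non-trivial complex abelian variety. In \cite[Section~8]{ccp-goe}, one finds a pre-injective algebraic cellular automaton over $(G,X,\C)$ that is not surjective. Thus, in characteristic zero, amenability can be removed from \cite[Corollary~1.2]{ccp-goe}, but not from the Myhill-type theorem from which that corollary was derived.
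\end{example}

\section{Questions}

\begin{question}
Does Theorem~\ref{t:main} hold for non-complete varieties over the field of algebraic numbers?
\end{question}

\begin{question}
Can normality be omitted from the last assertion of Theorem~\ref{t:main}?
\end{question}

\begin{question}
Let $X$ be an irreducible complex variety. Is every injective cellular automaton $X(\C)^G\to X(\C)^G$ surjective if its local defining map is only assumed to have a constructible graph?
\end{question}

\begin{question}
Let $A$ be a closed connected manifold. Is every injective cellular automaton $A^G\to A^G$ with continuous local defining map surjective, whatever the group $G$?
\end{question}

\end{document}
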